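\documentclass[a4paper,reqno]{amsart}
\usepackage[english]{babel}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{enumitem}
\setlist[enumerate]{leftmargin=*,label=(\roman*)}
\usepackage{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\NN}{\mathbb{N}}
\newcommand{\Rz}{\mathcal{R}}
\newcommand{\Sh}{\mathcal{O}}
\newcommand{\Net}{\mathcal{N}}
\newcommand{\chr}{\mathbf{1}}
\newcommand{\dd}{\mathrm{d}}
\newcommand{\ee}{\mathrm{e}}
\newcommand{\lie}[1]{\mathfrak{#1}}
\newcommand{\avg}[2]{\langle #1\rangle_{#2}}
\newcommand{\Sol}{\mathrm{Sol}}
\DeclareMathOperator*{\osc}{osc}
\DeclareMathOperator{\tr}{tr}

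\title[Riesz transforms and flow measures]{Riesz transforms on Gromov hyperbolic manifolds with flow measures and their stability on Lie groups}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Riesz transform, Gromov hyperbolic space, Damek--Ricci space, flow measure, quasi-isometry, Hodge projection}
\subjclass[2020]{42B20, 22E30, 58J35, 53C23}

\begin{document}

\begin{abstract}
Let $M$ be a Gromov hyperbolic manifold of bounded geometry with a flow measure, that is, a measure giving each unit ball roughly the mass of its shadow at infinity. We prove that the Riesz transform of the weighted Laplacian is $L^p$-bounded for all $p\in(1,\infty)$. Hyperbolicity and the flow condition are invariant under quasi-isometries. Hence the known theorem for the distinguished Laplacian on a Damek--Ricci space survives uniformly elliptic changes of coefficients of any size, and it extends to universal covers of closed negatively curved manifolds. We also show that a connected Lie group has this kind of stability if and only if it is nonamenable or Gromov hyperbolic.
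\end{abstract}

\maketitle

\section{Introduction}

Let $M$ be a complete connected Riemannian manifold, with distance $d$ and gradient $\nabla$, and let $\mu$ be a measure on $M$ of infinite total mass, with a smooth positive density $w$. We call $(M,\mu)$ a \emph{weighted manifold}, and take Lebesgue spaces and adjoints with respect to $\mu$. The Laplacian $\Delta=\nabla^*\nabla$ is essentially self-adjoint on $C_c^\infty(M)$, and the \emph{Riesz transform}
\[
\Rz=\nabla\Delta^{-1/2}
\]
is an isometry from $L^2$ functions to $L^2$ vector fields. We say that $(M,\mu)$ has \emph{bounded geometry} if its Ricci curvature is bounded below and the gradient and Hessian of $\log w$ are bounded. Nothing is required of the injectivity radius.

Chen, Jiang, Li and Li \cite{CJLL26}, building on \cite{OSS26}, recently proved that $\Rz$ is always $L^p$-bounded for $p\in(1,2]$. For $p>2$ boundedness may fail. It holds when the Bakry--\'Emery curvature is nonnegative, and when the geometry is bounded and $\Delta$ has a spectral gap \cite{B87}. It can also be deduced from assumptions on the heat semigroup; see \cite{ACDH04} for doubling manifolds and \cite{CDLY26} for general ones.

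A Damek--Ricci space with its right Haar measure is a weighted manifold that has exponential growth, some negative curvature and no spectral gap. Its Laplacian is known as the distinguished Laplacian. Liu and Martini \cite{LM26} proved that the corresponding Riesz transform is $L^p$-bounded for all $p\in(1,\infty)$. This followed work on $ax+b$ groups \cite{GS99,HS03,M23}, on sub-Laplacians on extensions of Carnot groups \cite{MP24}, and on flow Laplacians on trees \cite{HS03,LMSTV23,MSTV25}. On groups, the proofs for $p>2$ start from exact formulas for heat kernels or resolvents, and so they depend on the precise form of the operator.

There is a reason to suspect that the precise form matters. Already on $\RR^2$, for any $p>2$, a bi-Lipschitz change of metric can destroy the $L^p$-boundedness of $\Rz$ \cite{Me63,AT98}. We show here that nothing of the kind happens on Damek--Ricci spaces: the theorem of \cite{LM26} follows from two coarse properties of the space. The first is Gromov hyperbolicity. The second is modelled on the flow measures on trees of \cite{LMSTV23,MSTV25}.

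\begin{definition}\label{def:flow}
Let $M$ be Gromov hyperbolic and $\xi\in\partial M$. The \emph{shadow} $\Sh_r(x)$ is the set of those $\zeta\in\partial M\setminus\{\xi\}$ that are joined to $\xi$ by a geodesic meeting the closed ball of centre $x$ and radius $r$. We call $\mu$ a \emph{flow measure} if there exist $\xi\in\partial M$, $r\geq1$ and a Borel measure $\nu$ on $\partial M\setminus\{\xi\}$ such that
\begin{equation}\label{eq:flow}
\mu(B(x,1))\simeq\nu(\Sh_r(x))\qquad\forall x\in M.
\end{equation}
\end{definition}

\begin{theorem}\label{thm:main}
Let $(M,\mu)$ be a Gromov hyperbolic weighted manifold of bounded geometry, where $\mu$ is a flow measure. Then $\Rz$ is $L^p$-bounded for all $p\in(1,\infty)$, and
\[
\|\nabla f\|_p\simeq_p\|\Delta^{1/2}f\|_p\qquad\forall f\in C_c^\infty(M).
\]
\end{theorem}

The flow condition cannot be dropped: on the real line with density $(1+|u|)^\gamma$, where $\gamma>0$ is arbitrarily small, the Riesz transform is unbounded for large $p$ \cite{HaS09}.

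Two weighted manifolds $(M,\mu)$ and $(M',\mu')$ will be called \emph{quasi-isometric} if there is a quasi-isometry $\Phi:M\to M'$ with $\mu'(B(\Phi(x),1))\simeq\mu(B(x,1))$. In bounded geometry, the remaining hypotheses of Theorem \ref{thm:main} are invariant under this relation.

To state a first consequence, let $G$ be a Lie group with right Haar measure $\rho$ and a basis $X_0,\dots,X_n$ of left-invariant vector fields. A smooth field $A=(a_{jk})$ of positive definite real symmetric matrices on $G$ is \emph{admissible} if $A$, $A^{-1}$, $X_jA$ and $X_jX_kA$ are bounded. We then set
\[
\Delta_A=-\sum_{j,k}X_ja_{jk}X_k.
\]
A \emph{Heintze group} is a semidirect product $N\rtimes\RR$, where $N$ is simply connected and nilpotent (possibly trivial), and $\RR$ acts through a derivation whose eigenvalues have positive real parts. Damek--Ricci spaces are Heintze groups.

\begin{corollary}\label{cor:heintze}
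If $G$ is a Heintze group and $A$ is admissible, then the operators $X_j\Delta_A^{-1/2}$ are bounded on $L^p(G,\rho)$ for all $p\in(1,\infty)$.
\end{corollary}

The $L^p$ bounds of \cite{LM26,M23} are the case $A=I$. Here $A$ need not be close to a constant, periodic, or convergent at infinity.

No transitive group action is needed either. On a rank-one symmetric space, the distinguished Laplacian is the ground state transform of the Laplace--Beltrami operator by a minimal eigenfunction at the bottom of the spectrum. This description makes sense in variable curvature.

\begin{corollary}\label{cor:cover}
Let $M$ be the universal cover of a closed manifold of negative sectional curvature. Let $\lambda_0$ be the bottom of the spectrum of its Laplace--Beltrami operator $\Delta_{\mathrm{LB}}$, and let $\varphi$ be the Martin kernel of $\Delta_{\mathrm{LB}}-\lambda_0$ with pole $\xi\in\partial M$. Then the Riesz transform of $\varphi^{-1}(\Delta_{\mathrm{LB}}-\lambda_0)\varphi$ is bounded on $L^p(M,\varphi^2\,\dd\mathrm{vol})$ for all $p\in(1,\infty)$.
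\end{corollary}

Our second theorem identifies all connected Lie groups on which the boundedness of the Riesz transform is stable in this way.

\begin{theorem}\label{thm:lie}
Let $G$ be a noncompact connected Lie group, with a left-invariant Riemannian metric and a right Haar measure.
\begin{enumerate}
\item If $G$ is nonamenable or Gromov hyperbolic, then on every weighted manifold of bounded geometry quasi-isometric to $G$ the Riesz transform is $L^p$-bounded for all $p\in(1,\infty)$.
\item Otherwise, for every $p>2$, there is a weighted manifold of bounded geometry quasi-isometric to $G$ on which the Riesz transform is not $L^p$-bounded.
\end{enumerate}
\end{theorem}

The nonamenable case of (i) is a standard consequence of the spectral gap. The new points are the amenable hyperbolic case and part (ii). For the latter, the known planar example is not enough, because groups such as $\Sol$ have no quotient isomorphic to $\RR^2$. On $\Sol$ we construct the coefficients from a multiplicative cascade, loosely inspired by the laminates of \cite{AFS08}.

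Theorem \ref{thm:main} is deduced from a large-scale estimate, in which the derivatives of the metric play no role. Let $\Pi=\Rz\Rz^*=\nabla\Delta^{-1}\nabla^*$ be the Hodge projection onto the closure of $\nabla C_c^\infty(M)$ in $L^2$. For a vector field $F$, set
\[
[F](x)=\Big(\frac{1}{\mu(B(x,1))}\int_{B(x,1)}|F|^2\,\dd\mu\Big)^{1/2}.
\]
Averages of this kind are customary in homogenization theory \cite{AKM19}. We call $(M,\mu)$ \emph{locally regular} if the doubling condition and the $L^1$ Poincar\'e inequality hold uniformly on balls of bounded radius.

\begin{theorem}\label{thm:large}
Let $(M,\mu)$ be a locally regular Gromov hyperbolic weighted manifold, where $\mu$ is a flow measure. Then, for all vector fields $F$ and functions $u$ in $L^2$,
\begin{align}
\|[\Pi F]\|_p&\lesssim\|[F]\|_p, && p\in[1,\infty],\label{eq:hodge}\\
\|[\Rz u]\|_p&\lesssim_p\|u\|_p, && p\in(2,\infty).\label{eq:large}
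\end{align}
\end{theorem}

Estimate \eqref{eq:hodge} includes both endpoints. It is the general form of a fact found by Gaudry and Sj\"ogren \cite{GS96} on rank-one Iwasawa groups, namely that the kernels of the operators $X_j\Delta^{-1}X_k$ are integrable at infinity.

Following Auscher and Coulhon \cite{AC05}, we split the proof of \eqref{eq:large} into a bound for $\Pi$ and a reverse inequality $\|\Delta^{1/2}f\|_q\lesssim\|\nabla f\|_q$ for $q<2$. Their arguments use doubling, which fails here, so both steps need different proofs.

The bound for $\Pi$ (Section \ref{s:hodge}) rests on the exponential decay of gradients of harmonic functions along cones opening away from $\xi$. We prove this in Section \ref{s:cones} by a De Giorgi iteration, in which depth in the cone supplies the gain that usually comes from a Sobolev inequality. The cutoffs come from the conformal deformation of \cite{BHK01}, whose use in potential theory is developed in \cite{BBS21}. For the reverse inequality (Section \ref{s:reverse}), we observe that any geodesic is close to the union of two segments pointing to $\xi$. A one-dimensional maximal function therefore yields a pointwise inequality of Haj\l asz type \cite{H96}, and Lipschitz truncation can replace the Calder\'on--Zygmund decomposition. The proofs of Theorems \ref{thm:main} and \ref{thm:large} and of the corollaries are completed in Section \ref{s:riesz}. Theorem \ref{thm:lie} is proved in Section \ref{s:lie}.

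We work only with Riemannian metrics, so the sub-Laplacians of \cite{MP24} are not covered. We obtain no endpoint bound for $\Rz^*$; see \cite{BL26} for endpoint results on Damek--Ricci spaces. Theorem \ref{thm:lie} also suggests a question that we cannot answer: for an infinite finitely generated amenable group, does the analogous stability force the group to be virtually cyclic?

\subsection*{Notation}
We write $a\lesssim b$ if $a\leq Cb$, with $C$ depending only on the space and on the parameters shown as subscripts, and $a\simeq b$ if both $a\lesssim b$ and $b\lesssim a$. The $\mu$-average of $f$ over $B$ is $\avg{f}{B}$. The heat semigroup is $P_t=\ee^{-t\Delta}$. All functions are real-valued, balls are open, and $0\in\NN$.

\section{Preliminaries}\label{s:prelim}

\subsection{Local theory}
Bounded geometry implies local regularity, by the inequalities of Bishop--Gromov and Buser. Local regularity implies, uniformly on balls of bounded radius, the $L^2$ Poincar\'e inequality, the mean value inequality for subharmonic functions, and the elliptic and parabolic Harnack inequalities; see \cite{HK00} and \cite[Chapter 5]{SC02}. By a subharmonic function we always mean a locally Lipschitz weak subsolution.

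Let $(M,\mu)$ be locally regular and set $m(x)=\mu(B(x,1))$, so that $m(x)\leq C^{1+d(x,y)}m(y)$. Fix a maximal $1$-separated set $\Net\subseteq M$. The unit balls centred in $\Net$ cover $M$, and the balls of any fixed radius centred in $\Net$ have bounded overlap. Hence
\begin{equation}\label{eq:discrete}
\|[F]\|_p\simeq\Big(\sum_{x\in\Net}m(x)\,[F](x)^p\Big)^{1/p}.
\end{equation}
It follows that $\|F\|_q\lesssim\|[F]\|_q$ for $q\leq2$, and that the norms $\|[\cdot]\|_p$ and $\|[\cdot]\|_{p'}$ are dual up to constants. By the local Poincar\'e inequality, every field in the range of $\Pi$ is the gradient of a function in $W^{1,2}_{\mathrm{loc}}$.

We shall use three known results.

\begin{proposition}\label{prp:known}
Let $(M,\mu)$ be a weighted manifold and $p\in(1,\infty)$.
\begin{enumerate}
\item {\rm\cite{CJLL26}} If $p\leq2$, then $\Rz$ is $L^p$-bounded.
\item {\rm\cite{B87}} If $(M,\mu)$ has bounded geometry, then $\nabla(1+\Delta)^{-1/2}$ is $L^p$-bounded, and $|\nabla P_1f|\lesssim P_1|\nabla f|$ for all $f\in C_c^\infty(M)$.
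\item {\rm\cite{Cow83}} If $\phi$ is bounded and holomorphic on the right half-plane, then $\|\phi(\Delta)\|_{p\to p}\lesssim_p\sup|\phi|$.
\end{enumerate}
\end{proposition}

Part (i) is stated in \cite{CJLL26} for the Riemannian measure. To obtain the weighted case, apply it to the complete warped product $M\times S^1$, whose fibre over $x$ has length $w(x)$, and to functions that are constant on the fibres.

\subsection{Heights and shadows}
From here to the end of Section \ref{s:reverse}, we assume the hypotheses of Theorem \ref{thm:large}. For the basic facts about hyperbolic spaces we refer to \cite[Chapter III.H]{BH99}.

Fix a ray $\gamma$ converging to $\xi$, and define the \emph{height} of a point and of a pair of points by
\[
h(x)=\lim_{t\to\infty}\big(t-d(x,\gamma(t))\big),\qquad h(x,y)=\tfrac12\big(h(x)+h(y)+d(x,y)\big).
\]
The functions $h$ and $h(x,\cdot)$ are $1$-Lipschitz, and $h(x,y)\geq\max\{h(x),h(y)\}$. Let $\delta$ be the constant in the four-point condition for the Gromov product. Writing that condition with base point $\gamma(t)$, and letting $t\to\infty$, we obtain
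\begin{equation}\label{eq:ultra}
h(x,y)\leq\max\{h(x,z),h(z,y)\}+\delta.
\end{equation}

For each $x\in M$, a limit of segments from $x$ to $\gamma(t)$ is a ray to $\xi$ along which $h$ increases at unit speed. We fix one such ray, and write $x^t$ for its point of height $t\geq h(x)$. Then $h(x,x^t)=t$, and two applications of \eqref{eq:ultra} give
\begin{equation}\label{eq:merge}
d(x^t,y^t)\leq4\delta\qquad\text{if } t\geq h(x,y).
\end{equation}
For $z\in\Net$ and $j\in\NN$, we choose $z_j\in\Net$ with $d(z_j,z^{h(z)+j})<1$. Thus $z_0=z$ and $d(z_j,z_{j+1})<3$.

For each $\zeta\in\partial M\setminus\{\xi\}$, a limit of the rays issuing from points tending to $\zeta$ is a geodesic $\gamma_\zeta$ from $\zeta$ to $\xi$ with $h(\gamma_\zeta(t))=t$. Every geodesic with these endpoints stays within bounded distance of $\gamma_\zeta$. So, if $\zeta\in\Sh_r(x)$, then $d(x,\gamma_\zeta(h(x)))\lesssim_r1$, and \eqref{eq:ultra} yields
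\begin{equation}\label{eq:shadow}
d(x^t,\gamma_\zeta(t))\lesssim_r1\qquad\forall\zeta\in\Sh_r(x)\quad\forall t\geq h(x).
\end{equation}
For $r'\geq r$, the shadow $\Sh_{r'}(x)$ is covered by the shadows $\Sh_r(z)$ with $z\in\Net\cap B(x,r'+1)$. Therefore \eqref{eq:flow} remains true if $r$ is increased.

The next lemma says that mass does not grow as one moves away from $\xi$.

\begin{lemma}\label{lem:layer}
For all $c>0$, $y\in M$, $t\geq h(y)$ and $s\in\RR$,
\[
\sum\{m(z): z\in\Net,\ h(y,z)\leq t+c,\ |h(z)-s|\leq c\}\lesssim_c m(y^t).
\]
\end{lemma}
\begin{proof}
Let $z$ occur in the sum and let $\zeta\in\Sh_r(z)$. By \eqref{eq:shadow} and \eqref{eq:merge}, the point $\gamma_\zeta(t+c)$ is within bounded distance of $y^t$. Hence $\Sh_r(z)\subseteq\Sh_{r'}(y^t)$, with $r'$ depending only on $c$. Also, $z$ is within bounded distance of $\gamma_\zeta(s)$, so these shadows have bounded overlap. Now apply \eqref{eq:flow}.
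\end{proof}

In particular $m(y^t)\gtrsim m(y)$, so flow measures automatically have infinite mass. We fix the constants
\[
R=4\delta+10,\qquad L=R+\delta+5.
\]
By the local Poincar\'e inequality,
\begin{equation}\label{eq:step}
|\avg{f}{B(x,1)}-\avg{f}{B(x',1)}|\lesssim\avg{|\nabla f|}{B(x,R)}\qquad\text{if } d(x,x')\leq R-1.
\end{equation}

\section{Harmonic functions on cones}\label{s:cones}

For $y\in M$ and $t>h(y)$, define the \emph{cone}
\[
U_t=U_t(y)=\{z\in M: h(y,z)<t\}.
\]
It is the disjoint union of the bounded \emph{layers}
\[
\Lambda_k^t=\{z\in U_t: t-k-1\leq h(z)<t-k\},\qquad k\in\NN.
\]
Lemma \ref{lem:layer} gives $\mu(\Lambda^t_k)\lesssim m(y^t)$. Note also that $B(y^t,r)\subseteq U_{t+r}$. We use the normalized energy
\[
E_t(v)=\frac1{m(y^t)}\int_{U_t}|\nabla v|^2\,\dd\mu.
\]
The aim of this section is the following decay estimate.

\begin{proposition}\label{prp:decay}
There exists $\alpha>0$ such that, if $T\geq h(y)+3L$ and $g$ is harmonic in $U_T(y)$, then
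\[
[\nabla g](y)\lesssim\ee^{-\alpha(T-h(y))}E_T(g)^{1/2}.
\]
\end{proposition}

We begin with cutoff functions. Fix $\varepsilon>0$ such that $\ee^{\varepsilon\delta}\leq2$.

\begin{lemma}\label{lem:cutoff}
For every $t>h(y)$ there is a locally Lipschitz function $\eta:M\to[0,1]$, equal to $1$ on $U_t$ and supported in $U_{t+L}$, such that $|\nabla\eta|\lesssim\ee^{\varepsilon(h-t)}$. Moreover:
\begin{enumerate}
\item if $v\geq0$ is subharmonic in $U_{t+L}$ and $E_{t+L}(v)<\infty$, then
\[
\int_{U_t}|\nabla v|^2\,\dd\mu\leq4\int v^2|\nabla\eta|^2\,\dd\mu;
\]
\item if $g>0$ is harmonic in $U_{t+L}$, then $E_t(\log g)\lesssim1$.
\end{enumerate}
\end{lemma}
\begin{proof}
By \eqref{eq:ultra}, the function $\varrho(x,z)=\ee^{\varepsilon h(x,z)}$ satisfies $\varrho(x,z)\leq2\max\{\varrho(x,x'),\varrho(x',z)\}$. Frink's chain lemma \cite[Section 2.2]{BS07} then gives $\varrho(x_0,x_n)\leq4\sum_i\varrho(x_{i-1},x_i)$ for every chain of points with $x_0\neq x_n$.

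Consider a curve from $z\in U_t$ to $z'\notin U_{t+L-1}$. Its length is at least $1$, and $h(z,z')\geq t$ by \eqref{eq:ultra}. Cut it into arcs of length between $1$ and $2$ and apply the chain inequality to their endpoints. This shows that the integral of $\ee^{\varepsilon h}$ along the curve is at least $c\,\ee^{\varepsilon t}$, for some constant $c>0$. If $d_\varepsilon$ is the distance with length element $\ee^{\varepsilon h}\,\dd s$, we can therefore take
\[
\eta=\big(1-c^{-1}\ee^{-\varepsilon t}d_\varepsilon(\cdot,U_t)\big)_+.
\]

To justify the use of $\eta$ in test functions, set $\chi_n=\min\{1,(2-(t-h)/n)_+\}$. Then $\eta\chi_n$ has compact support and $\chi_n\uparrow1$. The bound on the measure of layers gives
\begin{equation}\label{eq:recurrent}
\int_{U_{t+L}}|\nabla\chi_n|^2\,\dd\mu\lesssim m(y^t)/n,\qquad\int|\nabla\eta|^2\,\dd\mu\lesssim m(y^t).
\end{equation}

For (i), test $v$ against $\eta^2\chi_n\min\{v,K\}$. The term containing $\nabla\chi_n$ tends to $0$ as $n\to\infty$, by \eqref{eq:recurrent}. Letting then $K\to\infty$, we get $\int\eta^2|\nabla v|^2\leq2\int\eta v|\nabla v||\nabla\eta|$, and (i) follows from the Cauchy--Schwarz inequality.

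For (ii), testing $g$ against $\eta^2\chi_n^2/g$ gives $\int\eta^2\chi_n^2|\nabla\log g|^2\leq4\int|\nabla(\eta\chi_n)|^2$. Let $n\to\infty$ and use \eqref{eq:recurrent}.
\end{proof}

Next comes a Poincar\'e inequality on layers.

\begin{lemma}\label{lem:poincare}
Let $t>h(y)$, let $v$ be locally Lipschitz in $U_{t+L}$, and set $c=\avg{v}{B(y^t,1)}$. Then, for all $k\in\NN$,
\begin{equation}\label{eq:poincare}
\int_{\Lambda_k^t}|v-c|^2\,\dd\mu\lesssim(k+1)\,m(y^t)\,E_{t+L}(v).
\end{equation}
If $v$ is also subharmonic, then $v\leq c+C_kE_{t+L}(v)^{1/2}$ on $\Lambda_0^t\cup\dots\cup\Lambda_k^t$, where $C_k$ does not depend on $y$, $t$ or $v$.
\end{lemma}
\begin{proof}
Let $Z$ be the set of $z\in\Net$ such that $B(z,1)$ meets $\Lambda_k^t$. For $z\in Z$ we have $h(y,z)<t+1$ and $t+1<h(z)+k+3<t+4$. So $d(z_{k+3},y^t)\leq4\delta+5$ by \eqref{eq:merge}, and the balls $B(z_j,R)$ with $j\leq k+3$ lie in $U_{t+L}$ by \eqref{eq:ultra}. Set $a(x)=\avg{|\nabla v|^2}{B(x,R)}$. The local Poincar\'e inequality, \eqref{eq:step} and the Cauchy--Schwarz inequality give
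\[
\avg{|v-c|^2}{B(z,2)}\lesssim(k+1)\sum_{j=0}^{k+3}a(z_j).
\]
Multiply by $m(z)$ and sum over $z\in Z$. A given $x\in\Net$ equals $z_j$ for at most three values of $j$, and only if $h(x,z)\leq h(x)+2$. By Lemma \ref{lem:layer}, the total coefficient of $a(x)$ is thus at most a multiple of $(k+1)m(x)$. By bounded overlap,
\[
\sum_{z\in Z}\int_{B(z,2)}|v-c|^2\,\dd\mu\lesssim(k+1)\int_{U_{t+L}}|\nabla v|^2\,\dd\mu,
\]
which implies \eqref{eq:poincare}. Since $d(z,y^t)\leq k+R$, we have $m(z)\gtrsim_km(y^t)$. The last claim then follows from the mean value inequality on the balls $B(z,2)$.
\end{proof}

The constants $C_k$ may grow exponentially with $k$. The next lemma removes this dependence.

\begin{lemma}\label{lem:degiorgi}
Let $t>h(y)$ and let $v$ be subharmonic in $U_{t+2L}$. Then
\[
\sup_{U_t}v\leq\sup_{B(y^t,R)}v+CE_{t+2L}(v)^{1/2}.
\]
\end{lemma}
\begin{proof}
If $y'\in U_t(y)$, then $U_{t+L}(y')\subseteq U_{t+2L}(y)$ and $d((y')^t,y^t)\leq4\delta$. So it is enough to prove that, for any $y$, any $t>h(y)$ and any $v$ that is subharmonic with finite energy in $U_{t+L}(y)$,
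\begin{equation}\label{eq:pointwise}
v(y)\leq\sup_{B(y^t,1)}v+CE_{t+L}(v)^{1/2}.
\end{equation}

Let $n\geq2L+1$ be an integer to be chosen. Set $t_j=t-2Lj$ and $c_0=\sup_{B(y^t,1)}v$. As long as $t_j>h(y)$, define
\[
v_j=(v-c_j)_+,\qquad e_j=E_{t_j+L}(v_j),\qquad c_{j+1}=c_j+C_ne_j^{1/2}.
\]
Assume that $v_j$ vanishes on $B(y^{t_j},1)$, which is true for $j=0$. By Lemma \ref{lem:poincare},
\begin{equation}\label{eq:vanish}
v\leq c_{j+1}\qquad\text{on }\Lambda_0^{t_j}\cup\dots\cup\Lambda_n^{t_j}.
\end{equation}
If $t_{j+1}\leq h(y)$, then this union contains $y$, so $v(y)\leq c_{j+1}$ and we stop.

Otherwise the union contains $B(y^{t_{j+1}},1)$, so $v_{j+1}$ vanishes on that ball. Apply Lemma \ref{lem:cutoff}(i) to $v_{j+1}$, with the cutoff that equals $1$ on $U_{t_j-L}=U_{t_{j+1}+L}$. By \eqref{eq:vanish}, only the layers of index $k>n$ contribute. Since $v_{j+1}\leq v_j$, estimate \eqref{eq:poincare} gives
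\[
e_{j+1}\lesssim\frac1{m(y^{t_j})}\sum_{k>n}\ee^{-2\varepsilon k}\int_{\Lambda_k^{t_j}}v_j^2\,\dd\mu\lesssim e_j\sum_{k>n}(k+1)\ee^{-2\varepsilon k},
\]
with constants independent of $n$. We choose $n$ so large that $e_{j+1}\leq e_j/4$. Then all the levels $c_j$ are at most $c_0+2C_ne_0^{1/2}$, and \eqref{eq:pointwise} follows.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prp:decay}]
We may assume that $E_T(g)<\infty$. Apply Lemma \ref{lem:degiorgi} to $\pm g$ with $t=T-2L$. The oscillation of $g$ on $B(y^t,R)$ is controlled by the Poincar\'e and mean value inequalities on $B(y^t,2R)\subseteq U_T$. We obtain
\begin{equation}\label{eq:osc0}
\osc_{U_{T-2L}}g\lesssim E_T(g)^{1/2}.
\end{equation}

Now let $h(y)<t\leq T-5L$. Let $\tilde g$ be any affine function of $g$ such that $0<\tilde g<1$ on $U_{t+3L}$ and $\tilde g(y^t)\geq1/2$. By the Harnack inequality, $\tilde g\gtrsim1$ on $B(y^t,R)$. The function $v=-\log\tilde g$ is subharmonic, and $E_{t+2L}(v)\lesssim1$ by Lemma \ref{lem:cutoff}(ii). Lemma \ref{lem:degiorgi} then shows that $v\lesssim1$ on $U_t$, that is, $\tilde g\geq c$ on $U_t$ for a constant $c\in(0,1)$. Since $\tilde g$ can be chosen with oscillation on $U_{t+3L}$ arbitrarily close to $1$ (unless $g$ is constant there), we get
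\[
\osc_{U_t}g\leq(1-c)\osc_{U_{t+3L}}g.
\]
Iterating this and using \eqref{eq:osc0}, we bound the oscillation of $g$ on $B(y,2)\subseteq U_{h(y)+2}$ by a multiple of $\ee^{-\alpha(T-h(y))}E_T(g)^{1/2}$. The Caccioppoli inequality on $B(y,2)$ finishes the proof.
\end{proof}

\section{\texorpdfstring{$L^p$}{Lp}-boundedness of the Hodge projection at large scales}\label{s:hodge}

We write $B_x=B(x,1)$, and $\|\cdot\|$ for the operator norm on $L^2$. Applying Proposition \ref{prp:decay} in each variable gives the following off-diagonal bound.

\begin{proposition}\label{prp:offdiag}
For all $x,y\in M$,
\[
\|\chr_{B_x}\Pi\chr_{B_y}\|\lesssim\ee^{-\alpha d(x,y)}\,\frac{\sqrt{m(x)m(y)}}{m(x^{h(x,y)})}.
\]
\end{proposition}
\begin{proof}
Set $T=h(x,y)$ and $T'=T-\delta-1$. For $z\in\{x,y\}$, let
\[
\beta_z=\ee^{-\alpha(T-h(z))}\big(m(z)/m(z^T)\big)^{1/2}.
\]
Since $d(x,y)=2T-h(x)-h(y)$ and $m(x^T)\simeq m(y^T)$, the claimed bound is comparable to $\beta_x\beta_y$.

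Call $z$ \emph{deep} if $T'\geq h(z)+3L$. Set $V_z=U_{T'}(z)$ if $z$ is deep, and $V_z=B_z$ otherwise. In both cases $B_z\subseteq V_z$. If $z$ is not deep, then $\beta_z\simeq1$, so there is nothing to prove unless one of $x,y$ is deep. In that case $V_x$ and $V_y$ are disjoint, by \eqref{eq:ultra} and the Lipschitz property of the height.

Let $W$ be a measurable set disjoint from $V_z$. For any $F\in L^2$, the field $\Pi(\chr_WF)$ is the gradient of a function that is harmonic in $V_z$. Therefore
\[
\|\chr_{B_z}\Pi\chr_W\|\lesssim\beta_z\|\chr_{V_z}\Pi\chr_W\|.
\]
This is Proposition \ref{prp:decay} if $z$ is deep, and is trivial otherwise. As $\Pi$ is an orthogonal projection,
\[
\|\chr_{B_x}\Pi\chr_{B_y}\|\lesssim\beta_x\|\chr_{V_x}\Pi\chr_{B_y}\|=\beta_x\|\chr_{B_y}\Pi\chr_{V_x}\|\lesssim\beta_x\beta_y.\qedhere
\]
\end{proof}

\begin{proof}[Proof of \eqref{eq:hodge}]
Decompose $F$ along a partition of $M$ subordinate to the balls $B_y$, $y\in\Net$. Proposition \ref{prp:offdiag} gives
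\[
[\Pi F](x)\lesssim\sum_{y\in\Net}K(x,y)\,[F](y)\,m(y),\qquad K(x,y)=\frac{\ee^{-\alpha d(x,y)}}{m(x^{h(x,y)})}.
\]
By \eqref{eq:merge}, $K(x,y)\simeq K(y,x)$. Fix $x$, and group the points $y\in\Net$ according to the integer parts $j$ of $h(x,y)-h(x)$ and $k$ of $h(x,y)-h(y)$. Within a group $d(x,y)\geq j+k$. By Lemma \ref{lem:layer}, the sum of $m(y)$ over the group is at most a multiple of $m(x^{h(x)+j})$. Hence
\[
\sum_{y\in\Net}K(x,y)\,m(y)\lesssim\sum_{j,k\in\NN}\ee^{-\alpha(j+k)}<\infty.
\]
Schur's test and \eqref{eq:discrete} now give \eqref{eq:hodge} for all $p\in[1,\infty]$.
\end{proof}

\section{The reverse Riesz inequality}\label{s:reverse}

Recall that $\Rz^*\nabla f=\Delta^{1/2}f$ when $f\in W^{1,2}(M)$. We need the reverse inequality also for functions that are not in $L^2$, so we state it in terms of $\Rz^*$.

\begin{proposition}\label{prp:reverse}
Let $q\in(1,2)$. For all $f\in C^\infty(M)$ with $\nabla f\in L^2\cap L^q$,
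\[
\|\Rz^*\nabla f\|_q\lesssim_q\|\nabla f\|_q.
\]
\end{proposition}

The geometry enters only through the following pointwise inequality.

\begin{lemma}\label{lem:hajlasz}
Let $q\in(1,\infty)$ and $f\in C^\infty(M)$. There is a lower semicontinuous function $H\geq|\nabla f|$ such that $\|H\|_q\lesssim_q\|\nabla f\|_q$ and
\begin{equation}\label{eq:hajlasz}
|f(x)-f(y)|\leq d(x,y)\,(H(x)+H(y))\qquad\forall x,y\in M.
\end{equation}
\end{lemma}
\begin{proof}
Let $H_0$ be the uncentred maximal function of $|\nabla f|$ over balls of radius at most $R$. By local doubling, $\|H_0\|_q\lesssim_q\|\nabla f\|_q$. For $z\in\Net$, define
\[
a(z)=\avg{|\nabla f|}{B(z,R)},\qquad a^*(z)=\sup_{n\in\NN}\frac1{n+1}\sum_{j=0}^na(z_j).
\]
We take $H=C\big(H_0+\sum_{z\in\Net}a^*(z)\chr_{B_z}\big)$, with $C$ large.

For $d(x,y)\leq1$, inequality \eqref{eq:hajlasz} follows from the local Poincar\'e inequality by the usual telescoping argument \cite[Theorem 3.2]{HK00}. For $d(x,y)>1$, choose $z,z'\in\Net$ with $x\in B_z$ and $y\in B_{z'}$. The same argument gives $|f(x)-\avg{f}{B_z}|\lesssim H_0(x)$, and likewise at $y$. Let $n=\lceil h(z,z')-h(z)\rceil$ and $n'=\lceil h(z,z')-h(z')\rceil$. Then $n+n'\leq d(x,y)+4$, and $d(z_n,z'_{n'})\leq4\delta+4$ by \eqref{eq:merge}. Summing \eqref{eq:step} along the two chains,
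\[
|\avg{f}{B_z}-\avg{f}{B_{z'}}|\lesssim(n+1)a^*(z)+(n'+1)a^*(z'),
\]
and \eqref{eq:hajlasz} follows.

It remains to estimate $a^*$. Fix $\zeta\in\partial M\setminus\{\xi\}$. By \eqref{eq:shadow}, there is a constant $r'\geq r$ such that
\[
d\big(z_j,\gamma_\zeta(\lfloor h(z)\rfloor+j)\big)<r'\qquad\text{whenever }\zeta\in\Sh_r(z),\ j\in\NN.
\]
For $k\in\ZZ$, let $b(k)$ be the maximum of $a$ on $\Net\cap B(\gamma_\zeta(k),r')$. If $\zeta\in\Sh_r(z)$, then $a^*(z)$ is at most the one-sided Hardy--Littlewood maximal function of $b$ at $\lfloor h(z)\rfloor$. Each integer arises in this way from boundedly many $z$. The maximal theorem on $\ZZ$ therefore gives
\[
\sum_{z\,:\,\zeta\in\Sh_r(z)}a^*(z)^q\lesssim_q\sum_{k\in\ZZ}b(k)^q\lesssim\sum_{z\,:\,\zeta\in\Sh_{r'}(z)}a(z)^q.
\]
Integrate the outer inequality with respect to $\nu$. By \eqref{eq:flow},
\[
\sum_{z\in\Net}m(z)\,a^*(z)^q\lesssim_q\sum_{z\in\Net}m(z)\,a(z)^q\lesssim\|\nabla f\|_q^q.\qedhere
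\]
\end{proof}

The next lemma holds on any weighted manifold. It takes the place of the sum over Whitney balls in the doubling theory.

\begin{lemma}\label{lem:escape}
Let $\Omega\subseteq M$ be an open set of finite measure. Set
\[
D=d(\cdot,\Omega^c),\qquad\kappa=\int_0^\infty P_t\chr_{\Omega^c}\,t^{-3/2}\,\dd t.
\]
Then $\|D\kappa\|_{L^s(\Omega)}\lesssim_s\mu(\Omega)^{1/s}$ for all $s\in[2,\infty)$.
\end{lemma}
\begin{proof}
Let $\Omega_k=\{2^k\leq D<2^{k+1}\}$ and $\tilde\Omega_k=\{2^{k-1}\leq D\leq2^{k+2}\}$, for $k\in\ZZ$. Let $u(t)=P_t\chr_W$, where $W\subseteq\Omega^c$ is bounded, so that $0\leq u\leq1$. If $\eta$ is a bounded Lipschitz function vanishing on $\Omega^c$, then
\[
\frac{\dd}{\dd t}\int\eta^2u^2\,\dd\mu=-2\int\nabla(\eta^2u)\cdot\nabla u\,\dd\mu\leq2\int u^2|\nabla\eta|^2\,\dd\mu,
\]
and $\eta u(0)=0$. Fix an integer $n>s/2$. Apply this inequality $n$ times, with nested cutoffs between $\Omega_k$ and $\tilde\Omega_k$ that are functions of $D$ and have gradients at most $C_n2^{-k}$. We obtain
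\[
\int_{\Omega_k}u(t)^s\,\dd\mu\leq\int_{\Omega_k}u(t)^2\,\dd\mu\lesssim_n\min\{1,4^{-k}t\}^n\,\mu(\tilde\Omega_k).
\]
By monotone convergence, the same holds for $W=\Omega^c$. Minkowski's inequality gives
\[
\|\kappa\|_{L^s(\Omega_k)}\lesssim_s\mu(\tilde\Omega_k)^{1/s}\int_0^\infty\min\{1,4^{-k}t\}^{n/s}\,t^{-3/2}\,\dd t\lesssim_s2^{-k}\mu(\tilde\Omega_k)^{1/s}.
\]
The sets $\tilde\Omega_k\subseteq\Omega$ have bounded overlap, so the claim follows by summing $s$th powers.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prp:reverse}]
Let $H$ be as in Lemma \ref{lem:hajlasz}, and let $\lambda>0$. The set $\Omega=\{H>\lambda\}$ is open and has finite measure. By \eqref{eq:hajlasz}, the restriction of $f$ to $\Omega^c$ is $2\lambda$-Lipschitz. Extend it to a $2\lambda$-Lipschitz function $g$ on $M$, and set $b=f-g$. Then $|\nabla g|\leq2\min\{H,\lambda\}$ almost everywhere, so $\nabla g$ and $\nabla b$ are in $L^2$, and
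\begin{equation}\label{eq:good}
\|\Rz^*\nabla g\|_2^2\leq4\int\min\{H,\lambda\}^2\,\dd\mu.
\end{equation}
The function $b$ vanishes on $\Omega^c$. Comparing with a nearest point of $\Omega^c$, we see that $|b|\leq4DH$ on $\Omega$.

Let $b_K$ be the truncation of $b$ at the levels $\pm K$. Then $b_K\in W^{1,2}(M)$, and
\[
\Rz^*\nabla b_K=\Delta^{1/2}b_K=\frac1{2\sqrt\pi}\int_0^\infty(b_K-P_tb_K)\,t^{-3/2}\,\dd t
\]
as an improper integral in $L^2$. Since $b_K=0$ on $\Omega^c$ and $P_t$ is symmetric, the $L^1(\Omega^c)$ norm of this function is at most $\int|b|\kappa\,\dd\mu$. As $\nabla b_K\to\nabla b$ in $L^2$, the same bound holds for $\Rz^*\nabla b$.

Fix $q_0\in(1,q)$. By H\"older's inequality, Lemma \ref{lem:escape} with $s=q_0'$, and Chebyshev's inequality,
\begin{equation}\label{eq:bad}
\int_{\Omega^c}|\Rz^*\nabla b|\,\dd\mu\lesssim_{q_0}\|H\|_{L^{q_0}(\Omega)}\,\mu(\Omega)^{1/q_0'}\leq\lambda^{1-q_0}\int_\Omega H^{q_0}\,\dd\mu.
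\end{equation}
From \eqref{eq:good}, \eqref{eq:bad} and the bound $\mu(\Omega)\leq\lambda^{-q_0}\int_\Omega H^{q_0}\,\dd\mu$, we conclude that
\[
\mu\{|\Rz^*\nabla f|>2\lambda\}\lesssim_{q_0}\lambda^{-2}\int\min\{H,\lambda\}^2\,\dd\mu+\lambda^{-q_0}\int_{\{H>\lambda\}}H^{q_0}\,\dd\mu.
\]
Integrate against $\lambda^{q-1}\,\dd\lambda$. Since $q_0<q<2$, this gives $\|\Rz^*\nabla f\|_q\lesssim_q\|H\|_q\lesssim_q\|\nabla f\|_q$.
\end{proof}

\section{\texorpdfstring{$L^p$}{Lp}-boundedness of the Riesz transform}\label{s:riesz}

\subsection{The general result}

\begin{proof}[Proof of Theorem \ref{thm:large}]
It remains to prove \eqref{eq:large}. Let $q=p'$, and let $F$ be a smooth compactly supported vector field. Then $\Pi F=\nabla f$, where $f$ is smooth by elliptic regularity, and $\Rz^*F=\Rz^*\nabla f$. By Proposition \ref{prp:reverse} and \eqref{eq:hodge},
\[
\|\Rz^*F\|_q\lesssim_q\|\Pi F\|_q\lesssim\|[\Pi F]\|_q\lesssim\|[F]\|_q.
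\]
Now \eqref{eq:large} follows by duality.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
The range $p\leq2$ is Proposition \ref{prp:known}(i). Let $p>2$ and $u\in L^2\cap L^p$, and write
\[
\Rz u=\nabla(1+\Delta)^{-1/2}\phi(\Delta)u+\Rz P_1u,\qquad\phi(z)=(1+z)^{1/2}z^{-1/2}(1-\ee^{-z}).
\]
The first term is controlled in $L^p$ by parts (ii) and (iii) of Proposition \ref{prp:known}. For the second, part (ii) and the density of $\Delta^{1/2}C_c^\infty(M)$ in $L^2$ give $|\Rz P_1u|\lesssim P_1|\Rz u|$. By the parabolic Harnack inequality, the heat kernel satisfies $p_1(x,y)\lesssim p_2(x,y')$ for $d(y,y')\leq2$. Hence
\[
P_1|\Rz u|\lesssim P_2\Big(\sum_{z\in\Net}[\Rz u](z)\,\chr_{B_z}\Big).
\]
As $P_2$ is a contraction on $L^p$, estimates \eqref{eq:discrete} and \eqref{eq:large} give $\|\Rz P_1u\|_p\lesssim_p\|u\|_p$.

The equivalence of norms follows from the identities $\nabla f=\Rz\Delta^{1/2}f$ and $\Delta^{1/2}f=\Rz^*\nabla f$.
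\end{proof}

\subsection{Examples of flow measures}

\begin{lemma}\label{lem:qi}
Let $(M,\mu)$ and $(M',\mu')$ be locally regular and quasi-isometric. If $M$ is Gromov hyperbolic and $\mu$ is a flow measure, then the same is true of $M'$ and $\mu'$.
\end{lemma}
\begin{proof}
Hyperbolicity is a quasi-isometry invariant, and the quasi-isometry $\Phi$ induces a homeomorphism $\partial\Phi$ of the boundaries. Take $\xi'=\partial\Phi(\xi)$, and let $\nu'$ be the image of $\nu$. By the stability of quasi-geodesics, for each large $r'$ there is $r''$ such that
\[
\Sh_r(x)\subseteq(\partial\Phi)^{-1}\Sh_{r'}(x')\subseteq\Sh_{r''}(x)
\]
whenever $x'$ is within a fixed distance of $\Phi(x)$. Since \eqref{eq:flow} holds with both radii $r$ and $r''$, it holds on $M'$ with radius $r'$.
\end{proof}

\begin{lemma}\label{lem:heintze}
A Heintze group with any left-invariant metric is Gromov hyperbolic, and its right Haar measure is a flow measure.
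\end{lemma}
\begin{proof}
Let $G=N\rtimes\RR$, with derivation $\mathsf D$. The case $G=\RR$ is clear. Otherwise, by Lemma \ref{lem:qi}, we may use a left-invariant metric of negative curvature \cite{He74}. Then $G$ fixes a point $\xi\in\partial G$, and $\partial G\setminus\{\xi\}$ is identified with $N$, on which $(n,u)$ acts by $n'\mapsto n\,\ee^{u\mathsf D}(n')$. Let $\nu$ be the Haar measure of $N$. The element $x=(n,u)$ multiplies both $\nu$ and $\dd\rho=\dd n\,\dd u$ by $\ee^{u\tr\mathsf D}$. Moreover $\Sh_1(x)=x\Sh_1(e)$, and $\Sh_1(e)$ is compact with nonempty interior. So $\nu(\Sh_1(x))/\rho(B(x,1))$ is a positive constant.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:heintze}]
Give $G$ the metric whose matrix in the frame $(X_j)$ is $A^{-1}$, and the measure $\rho$. The Laplacian of this weighted manifold is $\Delta_A$. Admissibility implies that it has bounded geometry, and it is quasi-isometric to $G$ through the identity map. Apply Lemmas \ref{lem:qi} and \ref{lem:heintze} and Theorem \ref{thm:main}.
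\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:cover}]
Let $\mathcal G$ be the Green function of $\Delta_{\mathrm{LB}}-\lambda_0$, which is finite off the diagonal. We use the following results of Ledrappier and Lim \cite{LL21}.
\begin{enumerate}[label=(\alph*)]
\item The Martin kernel $k(x,y,\zeta)=\lim_{z\to\zeta}\mathcal G(y,z)/\mathcal G(x,z)$ exists for every $\zeta\in\partial M$.
\item Ancona's inequality $\mathcal G(z,z')\simeq\mathcal G(z,y)\mathcal G(y,z')$ holds whenever $y$ lies on the segment from $z$ to $z'$ and is far enough from its endpoints.
\item There is a family $(\nu_x)_{x\in M}$ of nonzero finite measures on $\partial M$, equivariant under the deck group, such that $\dd\nu_y=k(x,y,\cdot)^2\,\dd\nu_x$.
\end{enumerate}
Here $\varphi=k(o,\cdot,\xi)$ for a base point $o$. The operator in the statement is the Laplacian of $(M,\mu)$, where $\dd\mu=\varphi^2\,\dd\mathrm{vol}$. By the Harnack inequality and interior elliptic estimates, $(M,\mu)$ has bounded geometry and $\mu(B(y,1))\simeq\varphi(y)^2$.

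For $\zeta\neq\xi$, consider the Na\"im kernel
\[
\Theta_y(\zeta)=\limsup_{z\to\zeta,\ z'\to\xi}\frac{\mathcal G(z,z')}{\mathcal G(z,y)\,\mathcal G(y,z')}.
\]
By (a), $\Theta_o=\varphi(y)\,k(o,y,\cdot)\,\Theta_y$. So, by (c), the measure $\dd\nu=\Theta_o^2\,\dd\nu_o$ satisfies $\dd\nu=\varphi(y)^2\,\Theta_y^2\,\dd\nu_y$ for every $y$. By (b) and the Harnack inequality, $\Theta_y\simeq1$ on $\Sh_1(y)$.

The shadow $\Sh_1(y)$ contains a cap of fixed angular radius as seen from $y$. The measures $\nu_y$ have full support, because the deck group acts minimally on $\partial M$. By cocompactness, $\nu_y(\Sh_1(y))\simeq1$. Thus $\nu(\Sh_1(y))\simeq\varphi(y)^2$, so $\mu$ is a flow measure and Theorem \ref{thm:main} applies.
\end{proof}

\section{Stability on Lie groups}\label{s:lie}

In this section Lie groups carry a right Haar measure, $\nabla$ denotes the gradient in a left-invariant frame $(X_j)$, and $\nabla^*F=-\sum_jX_jF_j$. For $a,b>0$, let $\Sol_{a,b}=\RR^2\rtimes\RR$ be the group with coordinates $(x,y,u)$, right Haar measure $\dd x\,\dd y\,\dd u$ and left-invariant frame
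\[
X_0=\partial_u,\qquad X_1=\ee^{au}\partial_x,\qquad X_2=\ee^{-bu}\partial_y.
\]

\subsection{Reduction to two model groups}

The first part of the next lemma is the well-known passage to the real shadow \cite{GW88,C08}. We include the argument in order to keep track of the measures.

\begin{lemma}\label{lem:structure}
A noncompact amenable connected Lie group $G$ is quasi-isometric, as a weighted manifold, to a simply connected solvable Lie group $T$ with real roots. Either $T$ is a Heintze group, or it has a quotient isomorphic to $\RR^2$ or to some $\Sol_{a,b}$.
\end{lemma}
\begin{proof}
The measure of $B(x,1)$ is determined, up to a constant factor, by the value of the modular function at $x$. So both the quotient by a compact normal subgroup and the inclusion of a closed normal cocompact subgroup are quasi-isometries of weighted manifolds.

Let $N$ be the nilradical of $G$ and $W$ its maximal torus, which is normal in $G$. As $G$ is amenable, $G/N$ is the direct product of some $\RR^k$ and a compact group. The preimage $S$ of $\RR^k$ in $G/W$ is closed, normal, cocompact, solvable and simply connected.

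Decompose the complexified Lie algebra of $S$ into root spaces with respect to a Cartan subalgebra. Regard the roots $\beta$ as linear forms on $\lie s$ vanishing on the nilradical. Let $\sigma(X)$ act on the root space of $\beta$ as multiplication by $i\operatorname{Im}\beta(X)$. The $\sigma(X)$ are commuting derivations of $\lie s$ with values in $[\lie s,\lie s]$. So $\sigma$ integrates to a homomorphism $\Sigma$ from $S$ to a torus $\mathbb T$ of automorphisms of $S$, which acts trivially on $S/[S,S]$. The map $(x,k)\mapsto\Sigma(x)k$ is then a homomorphism from $S\rtimes\mathbb T$ onto $\mathbb T$. Its kernel $T$ is diffeomorphic to $S$, and the roots of $T$ are the real parts of those of $S$. Both $S$ and $T$ are closed, normal and cocompact in $S\rtimes\mathbb T$, which proves the first claim.

If $\dim T/[T,T]\geq2$, then $T$ maps onto $\RR^2$. Otherwise $T=[T,T]\rtimes\RR$, and the derivation acts invertibly, with real eigenvalues, on the abelianization of $[\lie t,\lie t]$. If these eigenvalues all have the same sign, then $T$ is a Heintze group. If both signs occur, then $T$ maps onto some $\Sol_{a,b}$.
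\end{proof}

Fix $p>2$. We say that a Lie group is \emph{$p$-unstable} if the ratio
\begin{equation}\label{eq:ratio}
\frac{\|\nabla f\|_p}{\|F\|_p+\tau\|\psi\|_p+\tau^{-1}\|f\|_p}
\end{equation}
is unbounded over some family of data $(A,f,\psi,F,\tau)$ of the following kind: the matrices $A$ are admissible with uniform bounds, $f,\psi,F$ are smooth and compactly supported, $\tau>0$, and
\[
\Delta_Af=\psi+\nabla^*F.
\]
Under multiplication by a smooth function $\eta$, this equation becomes
\begin{equation}\label{eq:cut}
\Delta_A(\eta f)=\eta\psi+(F-A\nabla f)\cdot\nabla\eta+\nabla^*(\eta F+fA\nabla\eta).
\end{equation}

\begin{lemma}\label{lem:unstable}
Let $T$ be a simply connected solvable Lie group with a simply connected $p$-unstable quotient $Q$. Then there is an admissible $A$ on $T$ such that $\nabla\Delta_A^{-1/2}$ is not $L^p$-bounded.
\end{lemma}
\begin{proof}
We first show that $T$ is $p$-unstable. Let $K$ be the kernel of $T\to Q$. Choose a frame on $T$ consisting of lifts of the frame of $Q$ and of a frame of $K$. Pull back the data from $Q$, extending $A$ by the identity and $F$ by zero. The equation is preserved.

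Choose a smooth section $s:Q\to T$. In the coordinates $k\,s(q)$, the right Haar measure of $T$ is the product of those of $K$ and $Q$. As $K$ is amenable, there are $\eta_0\in C_c^\infty(K)$ with $\|\eta_0\|_p=1$ and $\|\nabla\eta_0\|_p$ arbitrarily small. The function $\eta(k\,s(q))=\eta_0(k)$ satisfies $|\nabla\eta|\leq C|\nabla\eta_0|(k)$ for $q$ in any fixed compact set. So \eqref{eq:cut} gives compactly supported data on $T$ whose four norms in \eqref{eq:ratio} are arbitrarily close to the original ones.

Take a sequence of data on $T$ whose ratios tend to infinity. Left translations do not change \eqref{eq:ratio}, so we may assume that their supports are far apart. Set $A=I+\sum_n\chi_n(A_n-I)$, where the cutoffs $\chi_n$ have disjoint supports and uniformly bounded derivatives, and $\chi_n=1$ near the $n$th support. Then $A$ is admissible, and \eqref{eq:ratio} is unbounded for this single $A$.

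Suppose that $\nabla\Delta_A^{-1/2}$ is $L^p$-bounded. By parts (i) and (iii) of Proposition \ref{prp:known}, the operators
\[
\tau^{-1}\nabla(\tau^{-2}+\Delta_A)^{-1}\qquad\text{and}\qquad\nabla(\tau^{-2}+\Delta_A)^{-1}\nabla^*
\]
are then $L^p$-bounded, uniformly in $\tau$. Since $(\tau^{-2}+\Delta_A)f=\tau^{-2}f+\psi+\nabla^*F$, the ratio \eqref{eq:ratio} is bounded. This is a contradiction.
\end{proof}

\subsection{Instability of the model groups}

For the plane we use a smooth version of Meyers's example \cite{Me63}.

\begin{lemma}\label{lem:plane}
The group $\RR^2$ is $p$-unstable for every $p>2$.
\end{lemma}
\begin{proof}
Fix $\gamma\in(0,1-2/p)$, and a smooth positive function $\lambda$ with $\lambda(r)=1$ for $r\leq1$ and $\lambda(r)=\gamma$ for $r\geq2$. In polar coordinates $(r,\theta)$, let $A$ have eigenvalue $1/\lambda(r)$ in the radial direction and $\lambda(r)$ in the angular one. Let $\phi$ solve $r\phi'=\lambda\phi$, with $\phi(r)=r$ near $0$. Then $g=\phi(r)\cos\theta$ is smooth, $\Delta_Ag=0$, and $\phi(r)$ is a multiple of $r^\gamma$ for $r\geq2$.

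Take $f=\chi(r/\tau)g$, with a cutoff $\chi$ equal to $1$ near $0$, and let $\psi=\Delta_Af$ and $F=0$. As $\tau\to\infty$, the numerator of \eqref{eq:ratio} stays bounded below, while the denominator is $O(\tau^{\gamma-1+2/p})$ and so tends to $0$.
\end{proof}

On $\Sol_{a,b}$ we send a unit current in the $u$ direction and concentrate it repeatedly as it approaches $u=0$. This is possible because horizontal lengths expand towards both ends of the $u$ axis, so that parallel channels can separate at one level and rejoin at another.

\begin{lemma}\label{lem:sol}
The group $\Sol_{a,b}$ is $p$-unstable for every $p>2$.
\end{lemma}
\begin{proof}
All functions will depend only on $u$ and $\theta=x+y$, and will be periodic in $\theta$. We compute $L^p$ norms with respect to $\dd u$ and the mean over a period. This suffices: multiplying by $\eta_0(x/\Lambda,y/\Lambda)$, where $\eta_0\in C_c^\infty(\RR^2)$, and using \eqref{eq:cut}, we obtain compactly supported data with the same ratio in the limit $\Lambda\to\infty$.

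Set $v=au/\log2$ for $u\geq0$ and $v=bu/\log2$ for $u\leq0$. Then
\[
\sigma:=(\ee^{2au}+\ee^{-2bu})^{1/2}\simeq2^{|v|},\qquad |X_1f|^2+|X_2f|^2=\sigma^2|\partial_\theta f|^2.
\]
Since $2^{p-1}>2$, there is a smooth $1$-periodic function $\omega$ such that
\[
0<\omega<2,\qquad\int_0^1\omega=1,\qquad\int_0^1\omega^p>2.
\]
Fix an integer $n\geq2$ and a large integer $\ell$. Constants denoted by $C_n$ may depend on $n$, but not on $\ell$. Set $r_j=2^{n-j}\ell$ and $\tau=r_1$, and define
\[
\omega_j(\theta)=\omega(2^{-r_j}\theta),\qquad J_0=1,\qquad J_j=\omega_1\cdots\omega_j\quad(1\leq j\leq n-1).
\]
Note that $|\partial_\theta J_j|\leq C_n2^{-r_j}$.

\emph{Step 1: the potential and the conductivity.} Let $f^0$ be odd, continuous and piecewise linear in $v$, with nodal values $f^0=r_jJ_{j-1}$ at $v=r_j$ for $1\leq j\leq n$, and with $f^0=v$ for $v\geq r_1$. Since $\omega<2$, we have $|f^0|\leq\tau$ for $|v|\leq\tau$. Define the conductivity $\kappa^0$ by the following table, which also records the slope of $f^0$ and the resulting current.
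\[
\begin{array}{c|c|c|c}
\text{zone}&\partial_vf^0&\kappa^0\,\dd v/\dd u&\kappa^0\,\partial_uf^0\\ \hline
|v|>r_1&1&1&J_0\\
r_{j+1}<|v|<r_j\ \ (1\leq j\leq n-1)&2J_{j-1}-J_j&\omega_j/(2-\omega_j)&J_j\\
|v|<r_n&J_{n-1}&1&J_{n-1}
\end{array}
\]
Let $f^1$, $\kappa$ and $J$ be the convolutions in $u$ of $f^0$, $\kappa^0$ and $\kappa^0\partial_uf^0$ with an even smooth probability density supported in $[-1,1]$. Take $A=\operatorname{diag}(\kappa,1,1)$. The function $\omega_j$ enters $\kappa$ only where $\sigma\lesssim2^{r_j}$. Hence $A$ is admissible, with bounds independent of $n$ and $\ell$.

\emph{Step 2: the error terms.} We have
\[
\Delta_Af^1=\nabla^*(\kappa\,\partial_uf^1-J,\ X_1f^1,\ X_2f^1)-\partial_uJ.
\]
The function $\kappa\,\partial_uf^1-J$ is bounded by $C_n$. It vanishes unless $u$ is within distance $1$ of a point where $v=0$ or $|v|=r_j$ for some $j$.

In the zone $r_{j+1}<|v|<r_j$ we have $|f^0|=r_jJ_{j-1}-(r_j-|v|)(2J_{j-1}-J_j)$. As $r_{j-1}=2r_j$, it follows that
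\[
\sigma|\partial_\theta f^0|\leq C_n\big(r_j2^{-r_j}+(r_j-|v|)2^{|v|-r_j}\big).
\]
In the central zone $\sigma|\partial_\theta f^0|\leq C_nr_n2^{-r_n}$, and in the outer zone $\partial_\theta f^0=0$. So $X_1f^1$ and $X_2f^1$ have $L^p$ norms at most $C_n$.

Finally, $\partial_uJ=\sum_{j=1}^{n-1}\beta_j(u)(J_j-J_{j-1})$, where $\beta_j$ is bounded and supported within distance $1$ of the two points with $|v|=r_j$. Let $\Omega$ be a periodic primitive of $\omega-1$, and set $\Omega_j=2^{r_j}\Omega(2^{-r_j}\theta)$. Then
\[
J_j-J_{j-1}=\partial_\theta(J_{j-1}\Omega_j)-\Omega_j\,\partial_\theta J_{j-1},\qquad|\Omega_j\,\partial_\theta J_{j-1}|\leq C_n2^{-\ell}.
\]
For any function $\Psi(u,\theta)$, we have $\partial_\theta\Psi=X_1(\ee^{au}\sigma^{-2}\Psi)+X_2(\ee^{-bu}\sigma^{-2}\Psi)$, which is the divergence of a field of length $|\Psi|/\sigma$. For $\Psi=\beta_jJ_{j-1}\Omega_j$ this length is at most $C_n$. Altogether,
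\[
\Delta_Af^1=\psi^1+\nabla^*F,\qquad\|F\|_p\leq C_n,\qquad\|\psi^1\|_p\leq C_n2^{-\ell},
\]
where $\psi^1$ and $F$ are supported in $\{|v|\leq2\tau\}$.

\emph{Step 3: the ratio.} Let $f=\chi(v/\tau)f^1$, where $\chi$ is smooth, equal to $1$ on $[-2,2]$ and supported in $[-3,3]$. Where $2\tau\leq|v|\leq3\tau$, we have $f^1=v$ and $\kappa$ is locally constant. So $\Delta_Af=\psi+\nabla^*F$, where $\psi-\psi^1$ is $O(\tau^{-1})$ and is supported in that region. Thus the denominator of \eqref{eq:ratio} is at most
\[
C\tau^{1/p}+C_n(1+\tau2^{-\ell}),
\]
with $C$ independent of $n$ and $\ell$.

The central zone alone shows that $\|\nabla f\|_p^p\gtrsim r_n\,\mathrm{mean}(J_{n-1}^p)$, and $r_n=2^{1-n}\tau$. As $\ell\to\infty$, the ratios of consecutive periods of $\omega_1,\dots,\omega_{n-1}$ tend to infinity. Hence the mean of $J_{n-1}^p$ tends to $(\int_0^1\omega^p)^{n-1}$. For $\ell$ large, the ratio \eqref{eq:ratio} is therefore at least a fixed multiple of
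\[
\Big(\frac12\int_0^1\omega^p\Big)^{(n-1)/p},
\]
which tends to infinity with $n$.
\end{proof}

\subsection{The classification}

\begin{proof}[Proof of Theorem \ref{thm:lie}]
Let $(M,\mu)$ have bounded geometry and be quasi-isometric to $G$.

If $G$ is nonamenable, then $\|f\|_2\lesssim\|\nabla f\|_2$ on $G$. This inequality passes to $(M,\mu)$ by discretization \cite{CSC95}. By interpolation, $P_t$ decays exponentially on $L^p$, so $\Delta^{-1/2}$ and $(1+\Delta)^{1/2}\Delta^{-1/2}$ are $L^p$-bounded. Proposition \ref{prp:known}(ii) then shows that $\Rz$ is $L^p$-bounded.

Assume now that $G$ is amenable, and let $T$ be as in Lemma \ref{lem:structure}. If $G$ is Gromov hyperbolic, then so is $T$. By the classification of hyperbolic connected Lie groups \cite{CT11}, a nontrivial hyperbolic simply connected solvable Lie group is a Heintze group. Lemmas \ref{lem:qi} and \ref{lem:heintze} and Theorem \ref{thm:main} then complete the proof of (i).

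If $G$ is not hyperbolic, then $T$ is not a Heintze group, so it maps onto $\RR^2$ or onto some $\Sol_{a,b}$. Given $p>2$, Lemmas \ref{lem:unstable}, \ref{lem:plane} and \ref{lem:sol} provide an admissible $A$ on $T$ such that $\nabla\Delta_A^{-1/2}$ is not $L^p$-bounded. The manifold $T$, with the metric $A^{-1}$ and the right Haar measure, has bounded geometry and is quasi-isometric to $G$. This proves (ii).
\end{proof}

\end{document}
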